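\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{{\operatorname{tr}}}
\newcommand{\crys}{{\operatorname{crys}}}
\newcommand{\dR}{{\operatorname{dR}}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
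\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bt}{\mathbf{t}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{Th}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{qn}[lemma]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Supersingular surfaces with many moduli]{The Tate conjecture for supersingular surfaces with many moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a supersingular surface has Picard number $b_2$ if it lifts to characteristic $0$ in a family on which two divisor classes impose $2p_g$ conditions. This gives the Tate conjecture for supersingular double planes of any degree and for supersingular quintics, outside a few explicit characteristics. It also gives the Birch and Swinnerton-Dyer conjecture for hyperelliptic Jacobians over $\F_q(t)$, $q$ odd, with squarefree discriminant and supersingular $L$-function.
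\end{abstract}
\subjclass[2020]{11G40, 14C25, 14J20, 11F27}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Supersingular $L$-functions} Let $\F_q$ be a finite field of characteristic $p$, with algebraic closure $k$, and let $l\ne p$ be a prime number. Let $S$ be a smooth projective $\F_q$-surface fibred over $\P^1$, with smooth, geometrically connected generic fibre $\Gamma$. Write $J$ for the Jacobian of $\Gamma$ over $K=\F_q(t)$, and suppose that $J$ has no constant part. Then $L(J,s)=P(q^{-s})$ for a polynomial $P$.

Kahn \cite{K} factors $P$ into the characteristic polynomials of two motives over $\F_q$. The first comes from the group $J(k(t))$. The second, the Tate--\v Safarevi\v c motive, has $l$-adic realisation $H^2_\tr(S_k,\Q_l)$, the quotient of $H^2(S_k,\Q_l)$ by the span of the divisor classes. The Birch and Swinnerton-Dyer conjecture for $J$ and the Tate conjecture for $S$ both amount to saying that $q$ is not an eigenvalue of Frobenius on this quotient.

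We are concerned with the extreme case. Call $S$ (resp. $L(J,s)$) \emph{supersingular} if every eigenvalue of Frobenius on $H^2(S_k,\Q_l)$ (resp. every inverse root of $P$) is $q$ times a root of unity. By the factorisation above, these two conditions are equivalent. By \cite{KaM} and Kronecker's theorem, they hold if and only if $H^2_\crys(S_k)$ is isoclinic of slope $1$; in particular they only depend on $S_k$. The conjectures then predict that $H^2_\tr(S_k,\Q_l)=0$, that is,
\begin{equation}\label{eq:rho}
\rho(S_k)=b_2(S_k),
\end{equation}
where $\rho$ denotes the Picard number.

For K3 surfaces, \eqref{eq:rho} was conjectured by Artin \cite{A1}. In odd characteristic it is a theorem of Maulik \cite{Ma}, Charles \cite{Ch} and Madapusi Pera \cite{MP}. Their proofs, and the extensions to other surfaces in \cite{HYZ,GY}, use the Kuga--Satake construction and so require $h^{2,0}=1$. For larger geometric genus, the standard source of \eqref{eq:rho} is a dominant map from a product of curves, as for Fermat surfaces \cite{T,SK}. The results below need neither.

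Suppose $p$ odd. We say that a hyperelliptic curve of genus $g$ over $K$ has \emph{squarefree discriminant} if, at every place of $k(t)$, it has an integral equation $y^2=f$, where $f$ is a binary form of degree $2g+2$ whose discriminant has valuation $0$ or $1$. Let $\delta$ be the number of places where the valuation is $1$.

\begin{Th}\label{t1} Suppose $p$ odd. Let $\Gamma/K$ be a hyperelliptic curve of genus $g\ge 2$ with squarefree discriminant and $\delta>0$. If $L(J,s)$ is supersingular, then
\[\ord_{s=1}L(J,s)=\rk J(K),\qquad \rk J(k(t))=\delta-4g,\]
the Tate--\v Safarevi\v c group of $J/K$ is finite, and the Birch and Swinnerton-Dyer formula for the leading coefficient holds.
\end{Th}

\begin{Th}\label{t2} Let $S/\F_q$ be a supersingular surface which is either\\
a) a double cover of $\P^2$ branched along a smooth curve of degree $2a$, with $p\nmid 2(2a-1)$, or\\
b) a smooth quintic in $\P^3$, with $p\ge 7$.\\
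Then \eqref{eq:rho} holds. Hence $S$ satisfies the Tate conjecture and, by \cite{Mi}, $\Br(S)$ is finite.
\end{Th}

The surfaces in a) are of general type for $a\ge4$, with $p_g=\binom{a-1}{2}$.

These theorems fall short of the general conjectures, since supersingularity is essential to the proof. It is a restrictive condition, which can be tested by counting points. It holds for instance for $y^2=x^{2a}+t^{2a}+1$ when $-1$ is a power of $p$ modulo $2a$ \cite{SK}. We do not construct new examples here.

\subsection{The method} Both theorems follow from a general criterion. Let $W=W(k)$, let $F$ be a finite extension of $W[1/p]$ and let $O$ be its ring of integers. We fix an isomorphism $\bar F\simeq \C$.

\begin{Th}\label{t3} Let $M$ be an $O$-scheme of finite type. Let $f:\sX\to M$ be a smooth proper algebraic space whose geometric fibres are connected surfaces, with a line bundle $\sH$ of positive self-intersection on the fibres. Let $x_0\in M(O)$ be a point at which $M_F$ is smooth. Write $S/k$ and $X/\C$ for the special and generic fibres over $x_0$, and put $h=p_g(X)$. Suppose that
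\begin{enumerate}
\item[(i)] $S$ is supersingular;
\item[(ii)] there are line bundles $L_1,L_2$ on $X$ such that the locus in $M(\C)$ where both $c_1(L_1)$ and $c_1(L_2)$ remain of type $(1,1)$ has codimension $2h$ at $x_0$.
\end{enumerate}
Then $\rho(S)=b_2(S)$.
\end{Th}

By Kudla and Millson, the Noether--Lefschetz cycles on the level covers of $M$ are the coefficients of modular forms. We restrict these cycles to a small $p$-adic disc around $x_0$. Every divisor class over this disc specialises to a divisor class on $S$. If $\rho(S)<b_2(S)$, a Fourier transform at $l$ then forces the restricted cycles to be homologically trivial. The heart of the proof is to show that one of them is not, once enough level structure at $p$ has been added. For this we use $p$-adic periods to construct an affinoid which is finite over the Artin--Schreier variety
\[\eta^p-\eta=z_1w_1+\dots+z_hw_h.\]
The Noether--Lefschetz locus of $L_1$ reduces to the linear space $z=\eta=0$, whose class is nonzero.

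Condition (ii) requires divisor classes to start from. We create them by a purely inseparable base change of a Lefschetz fibration, which introduces many $(-2)$-curves and does not change $H^2_\tr$.

Several ingredients have predecessors. Maulik \cite{Ma} used the modularity of Noether--Lefschetz divisors for Artin's conjecture, by intersecting them with complete supersingular curves. Playing the support of a function against that of its Fourier transform is familiar from the work of Li and Zhang on special cycles \cite{LZ}. Our coordinates at infinite level follow Scholze and Weinstein \cite{SW}. Affinoids with Artin--Schreier reduction were found in the Lubin--Tate tower by Weinstein and Boyarchenko, see \cite{BW}.

\subsection*{Contents of this paper} Section \ref{s:NL} recalls the theorem of Kudla and Millson. Section \ref{s:per} constructs the affinoid, and Theorem \ref{t3} is proven in Section \ref{s:t3}. In Section \ref{s:frob} we obtain condition (ii) from an inseparable base change. Theorems \ref{t1} and \ref{t2} are proven in Section \ref{s:appl}.

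\section{Noether--Lefschetz cycles}\label{s:NL}

\subsection{Reductions}\label{red} Until the end of Section \ref{s:t3}, we are in the situation of Theorem \ref{t3}. We freely replace $F$ by a finite extension; in particular we assume $\zeta_p\in F$. The geometric fibres of $f$ are smooth proper surfaces, hence projective.

If $h=0$, then $\rho(X)=b_2(X)$ and we conclude by specialisation. So suppose $h>0$. Replacing $L_1$ by a combination of $L_1$ and $\sH$, we may assume $L_1\cdot \sH=0$. By (ii), $c_1(L_1)$ is not torsion.

Cutting $M_F$ by general hypersurfaces through $x_0$, we get a smooth connected affine variety $U\subset M_F$ of dimension $2h$ which meets the locus of (ii) in the isolated point $x_0$.

\subsection{The theorem of Kudla and Millson}\label{km} Let $V$ be the orthogonal complement of $c_1(\sH)$ in $R^2f_*\Z(1)/\text{torsion}$ over $U(\C)$. It is a variation of Hodge structure, polarised by $Q(v)=-v\cdot v$. Write $V_0$ for its fibre at $x_0$, and put $v_1=c_1(L_1)\in V_0$. Let $U_N\to U_\C$ be the pointed connected Galois cover trivialising $V/N$.

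Let $\phi$ be a locally constant function with compact support on $V_0\otimes\A_f$, where $\A_f$ denotes the finite ad\`eles of $\Q$. Take $N$ sufficiently divisible. Then $\phi(v)$ makes sense for $x\in U_N(\C)$ and $v\in V_x\otimes\Q$. For $n>0$, let $Z(n,\phi)\subset U_N$ be the set of those $x$ for which $V_x\otimes \Q$ contains a Hodge class $v$ with $Q(v)=n$ and $\phi(v)\neq0$. It is Zariski closed \cite{CDK}, and its components have codimension $\le h$.

In the period domain, the locus $D_v$ where $v$ is a Hodge class is a complex submanifold of codimension $h$. The locally finite cycle $\sum_{Q(v)=n}\phi(v)D_v$ descends to the arithmetic quotient of level $N$. Let
\[c(n,\phi)\in H^{2h}(U_N(\C),\C)\]
be the pull-back of its class by the period map. By construction:
\begin{enumerate}
\item[(A)] $c(n,\phi)$ is supported on $Z(n,\phi)$.
\item[(B)] Suppose that $\phi$ is a characteristic function, and remove from $U_N$ the components of $Z(n,\phi)$ of codimension $<h$. Then $c(n,\phi)$ becomes the class of an effective cycle whose support is what remains of $Z(n,\phi)$.
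\end{enumerate}
For $\tau$ in the upper half-plane, put
\[\Theta(\phi)=\phi(0)\,c_h(R^2f_*\sO)+\sum_{n>0}c(n,\phi)e^{2\pi in\tau}.\]

\begin{thm}[{\cite{KM}; see \cite[Th. 1.2]{G} for period domains}]\label{tKM} The series $\Theta(\phi)$ is a modular form of weight $\frac12\rk V_0$. Under the metaplectic cover of $SL_2(\Z)$, it transforms through the Weil representation acting on $\phi$.
\end{thm}

We shall only use one consequence. Suppose that $\phi=\phi^l\otimes\phi_l$, with $\phi_l$ a function on $V_l:=V_0\otimes\Q_l$, and let $\hat\phi_l$ be the Fourier transform of $\phi_l$. Take $\gamma\in SL_2(\Z)$ close to $\left(\begin{smallmatrix}0&\mp1\\ \pm1&0\end{smallmatrix}\right)$ at $l$ and close to $1$ away from $l$. Then $\Theta(\phi^l\otimes\phi_l)|\gamma$ is a nonzero multiple of $\Theta(\phi^l\otimes\hat\phi_l)$. Hence, for any linear map $r$ on $H^{2h}(U_N(\C),\C)$,
\begin{equation}\label{eq:four}
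r\,\Theta(\phi^l\otimes\hat\phi_l)=0\quad\Longrightarrow\quad r\,\Theta(\phi^l\otimes\phi_l)=0 .
\end{equation}

\section{$p$-adic periods}\label{s:per}

\subsection{A small disc} Let $\Sp R$, with $R=F\langle \xi_1,\dots,\xi_{2h}\rangle$, be a closed polydisc in $U^{\rm an}$ centred at $x_0$. We take it so small that it comes from an $O\langle\xi\rangle$-point of $M$ congruent to $x_0$ modulo $p^2$. The pull-back of $\sX$ then defines a smooth proper formal scheme over $O\langle\xi\rangle$, with special fibre $S\times\A^{2h}_k$.

Let $H=H^2_\crys(S/W)[1/p]$, and let $\Lambda\subset H$ be the $\Q_p$-subspace on which the crystalline Frobenius equals $p$. Since $S$ is supersingular,
\[H=\Lambda\otimes_{\Q_p}W[1/p].\]
This is the only use of (i). We normalise the cup product $\langle\,,\rangle$ so that it is $\Q_p$-valued on $\Lambda$.

By \cite{BO}, $H^2_\dR(\sX_R/R)=\Lambda\otimes_{\Q_p}R$, and $\Lambda$ is horizontal. Choose a basis $\omega_1,\dots,\omega_h$ of $\Fil^2$, shrinking the disc if necessary. For $a\in\Lambda$, put
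\[\ob(a)=(\langle\omega_i,a\rangle)_i\in R^h.\]
Let $a_1,a_2\in\Lambda$ be the classes of the specialisations of $L_1,L_2$, and put
\[s=\ob(a_1),\qquad w=\ob(a_2).\]

The expansions of $s$ and $w$ at $x_0$ are determined by the Gauss--Manin connection, so they define the same formal locus as in the complex theory. By \S\ref{red}, $x_0$ is an isolated zero of $(s,w)$. Shrinking again, we may assume that it is the only one. A power of each $\xi_i$ then lies in the ideal $(s,w)$. After dividing the $\omega_i$ by a power of $p$, we therefore have at every point
\begin{equation}\label{eq:small}
|s|\le1\text{ and }|w|\le1\quad\Longrightarrow\quad|\xi|<1 .
\end{equation}
Here the norm of a tuple is the maximum of the norms of its entries.

\subsection{The universal cover}\label{cover} Let $\bar R$ be the union of the finite \'etale $R$-algebras in an algebraic closure of the fraction field of $R$. Its completion $\hat R$ for the spectral norm is perfectoid \cite[proof of Prop. 4.8]{Sc}. The Berkovich spectrum $\sM(\hat R)$ is compact and surjects onto that of every finite layer.

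By a \emph{classical point} we mean an $\bar F$-algebra homomorphism $x:\bar R\to\bar F$; we write $X_x$ for the corresponding complex surface. Fix a classical point above $x_0$, still denoted by $x_0$. This gives pointed maps $\Spec\bar R\to U_N$, and identifies the \'etale cohomology of each $X_x$ with that of $X$. With $\Z_l$-coefficients, this identification is the composite of the specialisation isomorphisms with the cohomology of $S$, because the special fibre of our formal scheme is constant.

Let $\B$ be the $\Q_p$-vector space of sequences $\epsilon=(\epsilon^{(n)})_{n\ge0}$ in $\hat R$ with $(\epsilon^{(n+1)})^p=\epsilon^{(n)}$ and $\epsilon^{(0)}-1$ topologically nilpotent. We embed it into $\mathbb{B}^+_\dR(\hat R)$ by $\epsilon\mapsto\log[\epsilon]$. Thus Fontaine's map $\theta$ sends $\epsilon$ to $\log\epsilon^{(0)}$. Let $\bt\in\B$ be a compatible system of primitive roots of unity. Elements of $\B$ can be evaluated at points of $\sM(\hat R)$.

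Put $T=H^2(X,\Z_p(1))/\text{torsion}$.

\begin{lemma}\label{lper} There is a $\Z_p$-linear map $y:T\to\Lambda\otimes_{\Q_p}\B$ with the following properties.\\
a) $\theta(y(\mu))\in\sum_i\hat R\,\omega_i$ for all $\mu\in T$.\\
b) If $y(\mu)=a\otimes\bt$ at a point $x\in\sM(\hat R)$, with $a\in\Lambda$, then $\ob(a)$ vanishes at $x$.\\
c) Let $x$ be a classical point, $L$ a line bundle on $X_x$, and $a\in\Lambda$ the class of its specialisation. Then $y(c_1(L))=a\otimes\bt$ at $x$.
\end{lemma}

\begin{proof} The relative crystalline comparison theorem \cite[Th. B]{GR} gives an isomorphism
\[H^2(X,\Q_p)\otimes\mathbb{B}_\crys(\hat R)\simeq \Lambda\otimes_{\Q_p}\mathbb{B}_\crys(\hat R).\]
It is compatible with Frobenius, and with the filtrations after extending scalars to $\sO\mathbb{B}_\dR(\hat R)$. Trivialise the Tate twist by $\bt$, and let $y(\mu)$ be $\bt^2$ times the image of $\mu$. Then
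\begin{equation}\label{eq:fil}
y(\mu)\in\Fil^2\bigl(H^2_\dR(\sX_R/R)\otimes_R\sO\mathbb{B}_\dR(\hat R)\bigr).
\end{equation}
So the coordinates of $y(\mu)$ in a basis of $\Lambda$ lie in $\mathbb{B}^+_\dR(\hat R)$, and Frobenius multiplies them by $p$. They are thus sections of $\sO(1)$ on the relative Fargues--Fontaine curve, that is, elements of $\B$ \cite[Prop. II.2.2]{FS}.

Applying $\theta$ to \eqref{eq:fil} gives a). For b), note that $\omega_i$ is orthogonal to $\Fil^1H^2_\dR$. Hence \eqref{eq:fil} gives $\langle y(\mu),\omega_i\rangle=0$ in $\sO\mathbb{B}^+_\dR/\Fil^2$. Lifting the $\xi_j$ to $\mathbb{A}_{\inf}(\hat R)$ defines a retraction of this ring onto $\mathbb{B}^+_\dR/\Fil^2$, compatible with $\theta$. Apply it and specialise to the completed residue field of $x$. We get $\bt\cdot\langle a,\omega_i\rangle(x)=0$ in $\Fil^1/\Fil^2$, which is b).

Finally, c) is the compatibility of the comparison isomorphisms for $X_x$ with first Chern classes; see \cite[\S3]{BO} and \cite[\S11]{IIK}.
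\end{proof}

\subsection{The affinoid} Consider the affinoid algebra
\[B=B^\circ[1/p],\qquad B^\circ=O\langle z_1,\dots,z_h,w_1,\dots,w_h\rangle[\eta]/(\eta^p-\eta-z\cdot w).\]
Call a classical point $x$ \emph{$\kappa$-special} if $X_x$ carries a line bundle $L$ which specialises to the class $a_1$ and satisfies $c_1(L)\equiv v_1 \pmod{p^\kappa T}$.

\begin{prop}\label{paff} There is an integer $\kappa\ge0$ with the following property. For every sufficiently large finite \'etale $R$-algebra $R'\subset\bar R$, there are an affinoid subdomain $\Sp A\subset\Sp R'$ containing $x_0$ and a finite homomorphism $B\to A$, such that $|z|<1$ and $|\eta|<1$ at every $\kappa$-special point lying over $\Sp A$.
\end{prop}

A homomorphism of affinoid algebras is finite if and only if its reduction is \cite[6.3.5, Th. 1]{BGR}. We shall use this in the following form:
\begin{equation}\label{eq:fin}
\parbox{.8\textwidth}{if $A$ is finite over $F\langle \alpha,\beta\rangle$ for two tuples of variables $\alpha,\beta$, and $|\alpha|<1$ on $\Sp A$, then $A$ is finite over $F\langle\beta\rangle$.}
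\end{equation}

\begin{proof} Put $\varpi=\zeta_p-1$ and $\varrho=|\varpi|^p$. Since $\varrho<|\varpi|$, the logarithm maps $\{|v-1|\le\varrho\}$ isometrically onto the closed disc of radius $\varrho$. Its kernel on $\{|v-1|<1\}$ is $\mu_{p^\infty}$. Therefore, if $|v-1|<1$,
\begin{equation}\label{eq:gap}
|\log v|\le\varrho\quad\Longrightarrow\quad |v-1|\le\varrho\ \text{ or }\ |v-1|\ge|\varpi|.
\end{equation}

Put $u=y(v_1)-a_1\otimes\bt$, and $\epsilon_a=\langle u,a\rangle\in\B$ for $a\in\Lambda$. By Lemma \ref{lper} a), we may write $\theta(u)=\sum z_i^0\omega_i$ with $z^0\in\hat R^h$. Then
\begin{equation}\label{eq:log}
\log\epsilon_a^{(n)}=p^{-n}\,z^0\cdot\ob(a).
\end{equation}

1) \emph{Choice of constants.} Let $e_1,\dots,e_b$ be a basis of $\Lambda$. The compact sets
\[K_m=\{x\in\sM(\hat R): |\epsilon_{e_j}^{(m)}(x)-1|\le\varrho\text{ for all }j\}\]
decrease with $m$. On their intersection we have $u=0$, hence $s=0$ by Lemma \ref{lper} b). So we may fix $m$ such that $|s|<1$ on $K_m$. Next fix $n\ge m$ such that $|p^{n-m}\ob(e_j)|\le1$ everywhere, for all $j$. Define elements of $\hat R$ by
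\begin{equation}\label{eq:fns}
z=\frac{z^0}{p^n\varpi^p},\qquad \eta=\frac{\epsilon_{a_2}^{(n+1)}-1}{\varpi},\qquad g_0=\epsilon_{a_2}^{(n)},\qquad g_j=\epsilon_{e_j}^{(m)}\quad(1\le j\le b).
\end{equation}

2) \emph{The domain at infinite level.} Let $\Omega\subset \sM(\hat R)$ be defined by $|z|\le1$ and $|w|\le1$. By \eqref{eq:log}, $|\log g_j|\le\varrho$ on $\Omega$ for $0\le j\le b$. By \eqref{eq:gap},
\[\sA=\{x\in\Omega:|g_j(x)-1|\le\varrho\text{ for }0\le j\le b\}\]
is open and closed in $\Omega$. It contains $x_0$, where $w=0$ and, by Lemma \ref{lper} c), $u=0$. Since $\sA\subset K_m$, \eqref{eq:small} gives $|\xi|<1$ on $\sA$.

On $\sA$ we have $|(1+\varpi\eta)^p-1|\le|\varpi|^p$, which forces $|\eta|\le1$. Moreover $p/\varpi^{p-1}\equiv-1 \pmod\varpi$. So, modulo functions of norm $<1$ on $\sA$,
\begin{equation}\label{eq:AS}
\eta^p-\eta\equiv\frac{g_0-1}{\varpi^p}\equiv\frac{\log g_0}{\varpi^p}=z\cdot w .
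\end{equation}

3) \emph{Special points.} At a $\kappa$-special point, Lemma \ref{lper} c) shows that $u$ has the same value as $y(\mu)$ for some $\mu\in p^\kappa T$. For $\epsilon\in\B$ and fixed $i$, the element $(\epsilon^{(i)})^{p^\kappa}$ tends to $1$ in $\hat R$ as $\kappa\to\infty$. Since $T$ is finitely generated, we may choose $\kappa$ so large that the functions $z,\eta$ of \eqref{eq:fns}, formed with $y(\mu)$ in place of $u$, have spectral norm $<1$ for all $\mu\in p^\kappa T$. Then $|z|<1$ and $|\eta|<1$ at all $\kappa$-special points.

4) \emph{Descent to finite level.} For $R'$ large, replace the functions \eqref{eq:fns} by elements of $R'$ at distance $<\varrho$ from them. This changes neither $\Omega$ nor $\sA$. It preserves the alternative \eqref{eq:gap} for the $g_j$ on $\Omega$, the congruence between the two ends of \eqref{eq:AS}, and the conclusion of 3).

The same inequalities now define a Weierstrass domain of $\Sp R'$ and an open and closed subset $\Sp A$ of it. Thus $A$ is a quotient of the Tate algebra over $R'$ on variables mapping to $z$ and $w$. In particular it is finite over $F\langle\xi,z,w\rangle$, hence over $F\langle z,w\rangle$ by \eqref{eq:fin}. By \eqref{eq:AS} and Hensel's lemma, we may add a topologically nilpotent element of $A$ to $\eta$ so that $\eta^p-\eta=z\cdot w$. This defines $B\to A$.
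\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s:t3}

\subsection{A nonzero cycle class} The special fibre of $\Spec B^\circ$ is the smooth $k$-variety
\[Y:\ \eta^p-\eta=z\cdot w.\]
Let $Y_0\simeq\A^h$ be its subvariety $z=\eta=0$.

\begin{lemma}\label{lAS} The class of $Y_0$ in $H^{2h}(Y,\Q_l(h))$ is nonzero.
\end{lemma}

\begin{proof} The group $\F_p$ acts on $Y$ by translating $\eta$. The locus $z=0$ is the disjoint union of the $p$ translates of $Y_0$. Its complement $Y'$ is covered by the open sets $z_i\ne0$. On any intersection of these we can solve for one of the $w_i$, so the action extends to the additive group and is trivial on cohomology. By Mayer--Vietoris, $\F_p$ acts trivially on $H^*(Y',\Q_l)$. In the Gysin sequence
\[H^{2h-1}(Y',\Q_l(h))\to\Q_l[\F_p]\to H^{2h}(Y,\Q_l(h)),\]
the kernel of the second map therefore consists of invariants. So it does not contain $Y_0$.
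\end{proof}

Let $A$ be as in Proposition \ref{paff}, with $R'$ so large that $\Spec\bar R\to U_N$ descends to $R'$. We enlarge $F$ so that $U_N$ and the finitely many subvarieties of it used below are defined over $F$. Both $A$ and $B$ are regular of pure dimension $2h$, so $B\to A$ is finite flat and has a trace map on \'etale cohomology. The homomorphism $O\to B^\circ$ is regular, hence a filtered colimit of smooth ones, hence locally acyclic. We get maps
\[H^{2h}(U_N)\to H^{2h}(A_{\bar F})\to H^{2h}(B_{\bar F})\simeq H^{2h}(B^\circ\otimes_O\bar O)\to H^{2h}(Y)\]
with coefficients $\Z/l^\nu(h)$, where $\bar O$ is the ring of integers of $\bar F$. On cycle classes they induce flat pull-back, finite push-forward and specialisation. Passing to the limit, we obtain a $\Q$-linear map
\[r:H^{2h}(U_N(\C),\Q)\to H^{2h}(Y,\Q_l(h)),\]
which we extend to complex coefficients by applying $-\otimes_\Q\C$. It factors through the cohomology of any Zariski open subset of $U_N$ containing the image of $\Sp A$.

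\begin{lemma}\label{lnv} Let $\phi$ be a characteristic function and let $n>0$. Suppose that the preimage $Z$ of $Z(n,\phi)$ in $\Sp A$ is nonempty, and that $|z|<1$ and $|\eta|<1$ on $Z$. Then $r(c(n,\phi))\ne0$.
\end{lemma}

\begin{proof} By \eqref{eq:fin}, $Z$ is finite over $\Sp F\langle w\rangle$, so $\dim Z\le h$. Since $\Sp A\to U_N^{\rm an}$ is \'etale, its image meets no component of $Z(n,\phi)$ of codimension $<h$. By (B) of \S\ref{km}, $c(n,\phi)$ pulls back to the class of a nonzero effective $h$-cycle supported on $Z$.

The push-forward of this cycle to $\Spec B$ is nonzero and effective. Its closure in $\Spec B^\circ$ meets the special fibre, because $p$ lies in the Jacobson radical of $B^\circ$. The functions $z$ and $\eta$ are nilpotent on this intersection. So the cycle specialises to a positive multiple of $Y_0$, and Lemma \ref{lAS} applies.
\end{proof}

\subsection{Conclusion} Let $E$ be the orthogonal complement of $\sH$ in $\NS(S)/\text{torsion}$. The form $Q$ is positive definite on $E$, and $E_l=E\otimes\Q_l$ is a nondegenerate subspace of $V_l$. Suppose that $\rho(S)<b_2(S)$, so that $E_l^\perp\ne0$ in $V_l$.

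Let $x$ be a classical point. A Hodge class in $V_x$ is the class of a line bundle, which specialises to $S$. By \S\ref{cover},
\begin{equation}\label{eq:sp}
\text{the image in $V_l$ of any Hodge class in $V_x$ lies in $E$.}
\end{equation}

Put $n_1=Q(v_1)$. Only finitely many elements of $E$ have norm $n_1$. So we may choose $\nu$ such that $v_1$ is the only one of them in $C=v_1+l^\nu V_0\otimes\Z_l$. Choose $\beta\in E_l^\perp$ so large that $C+\beta$ does not meet $E_l$. Let $\phi^l$ be the characteristic function of $v_1+p^\kappa V_0\otimes\prod_{l'\ne l}\Z_{l'}$, with $\kappa$ as in Proposition \ref{paff}, and put
\[\phi_l=1_C-1_{C+\beta}.\]
Finally choose $N$ adapted to $\phi^l\otimes 1_C$, $\phi^l\otimes\phi_l$ and $\phi^l\otimes\hat\phi_l$, then $R'$, $A$ and $r$ as above.

Translation by $\beta$ multiplies a Fourier transform by a character which is trivial on $E_l$. Hence $\hat\phi_l$ vanishes on $E_l$, and in particular at $0$. By \eqref{eq:sp}, no $Z(n,\phi^l\otimes\hat\phi_l)$ meets the image of $\Sp A$. By (A), $r\,\Theta(\phi^l\otimes\hat\phi_l)=0$, and \eqref{eq:four} gives $r\,\Theta(\phi^l\otimes\phi_l)=0$.

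Since $1_{C+\beta}$ also vanishes on $E_l$, we similarly have $r\,\Theta(\phi^l\otimes1_{C+\beta})=0$. Adding, we find
\[r(c(n_1,\phi^l\otimes1_C))=0.\]

On the other hand, $Z(n_1,\phi^l\otimes 1_C)$ contains $x_0$. Every classical point over this locus is $\kappa$-special, by \eqref{eq:sp} and the choice of $\nu$. Proposition \ref{paff} and Lemma \ref{lnv} now give $r(c(n_1,\phi^l\otimes1_C))\ne0$, a contradiction.\qed

\section{Inseparable base change}\label{s:frob}

\subsection{Statement} Suppose $p$ odd. We are given:
\begin{itemize}
\item a smooth projective morphism $\pi:P\to\P^1_W$ of relative dimension $2$;
\item a line bundle $\sN$ on $P$, with a section $\sigma$;
\item a vector bundle $\sE$ on $\P^1_W$, with a map $\sE\to\pi_*\sN$.
\end{itemize}
We assume that the zero locus $S\subset P_k$ of $\sigma$ is a smooth connected surface, and that $S\to\P^1$ is a \emph{Lefschetz fibration}: it is flat with smooth generic fibre, and each singular fibre has a single singular point, which is a node. Let $\Sigma\subset S$ be the set of these nodes.

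\begin{prop}\label{pfrob} Suppose that $H^1(\P^1_k,\sE_k(-1))=0$, that $\sE$ generates $\sN$ at the points of $\Sigma$, and that there are disjoint subsets $\Sigma_1,\Sigma_2\subset\Sigma$ such that
\begin{enumerate}
\item the evaluation map $H^0(\P^1_k,\sE_k(-1))\to k^{\Sigma_1\cup\Sigma_2}$ is surjective;
\item the evaluation maps $H^0(S,\omega_{S/\P^1})\to k^{\Sigma_i}$ are injective, for $i=1,2$.
\end{enumerate}
If $S$ is supersingular, then $\rho(S)=b_2(S)$.
\end{prop}

The proof occupies the rest of this section. Put $\Sigma'=\Sigma_1\cup\Sigma_2$. Let $d>|\Sigma|$ be a power of $p$, and denote by a star the base change by $t\mapsto t^d$ on $\P^1_W$.

The map $S^*\to S$ is a universal homeomorphism. The surface $S^*$ has a singularity of type $A_{d-1}$ over each point of $\Sigma$, and is smooth elsewhere. So the groups $H^2(-,\Q_l)$ and $\NS\otimes\Q$ of its minimal resolution $\tilde S$ are obtained from those of $S$ by adding the exceptional curves. In particular $\tilde S$ is supersingular, and it suffices to apply Theorem \ref{t3} to it.

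\subsection{The lift} Let $\sE'\subset\sE_k$ be the subsheaf of sections vanishing on $\Sigma'$. By (1), $H^1(\sE'(-1))=0$. Hence $\sE'$, like $\sE_k$, is a sum of line bundles of degrees $\ge0$. Their pull-backs $\sE'^*$ and $\sE_k^*$ are therefore globally generated, with $H^1=0$.

Let $M_0$ be the affine space $H^0(\P^1_W,\sE^*)$ over $W$. It parametrises the divisors $\sigma^*+e=0$ in $P^*$. We work near the origin of the special fibre.

Let $x\in\Sigma$, and let $u$ be a coordinate on the new $\P^1_W$ vanishing at a lift of the point under $x$. By the Morse lemma with parameters and Weierstrass preparation, the family has formal equation
\begin{equation}\label{eq:An}
\alpha\beta=u^d+b_{x,d-1}u^{d-1}+\dots+b_{x,0}
\end{equation}
at $x$, where the $b_{x,j}$ lie in the maximal ideal of the completed local ring of $M_0$. The derivative of a critical value is the value of the derivative at the critical point. So, up to a unit of $k[u]/u^d$, the differential of $\sum_j b_{x,j}u^j$ at the origin is the restriction map
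\[H^0(\sE_k^*)\to k[u]/u^d\]
to the subscheme $\alpha=\beta=u^d=0$. This subscheme is the inverse image of $x$ in $P_k^*$.

Since $H^1(\sE'^*)=0$, the $b_{x,j}$ with $x\in\Sigma'$ are part of a system of formal coordinates over $W$. Their zero locus $\Xi$ is formally smooth over $W$, with tangent space $H^0(\sE'^*)$.

Let $x\in\Sigma-\Sigma'$. The bundle $\sE'^*$ is globally generated, and agrees with $\sE_k^*$ near the point under $x$. So $b_{x,0}$ has nonzero differential on $\Xi$. As $k$ is infinite, we can choose $x_0\in\Xi(W)$ such that $b_{x,0}\not\equiv0\pmod{p^2}$ for all such $x$. The corresponding polynomials \eqref{eq:An} are Eisenstein, hence separable. Thus the generic fibre $X_0$ over $x_0$ has one singularity of type $A_{d-1}$ for each $x\in\Sigma'$, and no others.

By \cite{A2}, the simultaneous minimal resolutions of a family of surfaces with rational double points are represented by an algebraic space. Its henselisations are finite and surjective over those of the base. In characteristic $0$ and for type $A$, it is locally obtained by ordering the roots of the polynomials \eqref{eq:An}.

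Let $M$ be an affine \'etale chart of this space at the point corresponding to $\tilde S$. Let $\sX\to M$ be the resolved family, and let $\sH$ be the pull-back of an ample line bundle on $P^*$. The point $x_0$ lifts to $M(O)$ for a suitable $O$. At this point $M(\C)$ is smooth, and the roots $u_{x,1},\dots,u_{x,d}$ of \eqref{eq:An}, for $x\in\Sigma'$, are part of a system of local coordinates. It remains to check condition (ii) of Theorem \ref{t3}.

\subsection{The periods}

\begin{lemma}\label{ljet} Let $i\in\{1,2\}$. No nonzero section of $\omega_{X_0}$ vanishes on all the subschemes $\alpha=\beta=u^{d-1}=0$ attached to the points of $\Sigma_i$.
\end{lemma}

\begin{proof} These subschemes are flat over $W$. So, after scaling and reducing modulo $p$, such a section would give a nonzero section $\omega$ of $\omega_{S^*}$ with the same vanishing.

Put $\sV=\pi_*\omega_{S/\P^1}$, and let $\sV'\subset \sV$ be the subsheaf of sections vanishing on $\Sigma_i$. By flat base change, $\omega$ is a section of $\sV^*(-2)$. Multiplying it by a linear form vanishing under $x$ for each $x\in \Sigma_i$, we get a nonzero section of $\sV'^*(|\Sigma_i|-2)$. But $H^0(\sV')=0$ by (2), so the summands of $\sV'^*$ have degrees $\le-d$. This contradicts $d>|\Sigma|$.
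\end{proof}

We now work on a small neighbourhood of $x_0$ in $M(\C)$. For $x\in\Sigma'$ and $2\le j\le d$, let $\delta_{x,j}$ be the vanishing cycle fibred in circles over a path from $u_{x,1}$ to $u_{x,j}$. On the resolution $X$ of $X_0$, it is a combination of exceptional curves. So we may define line bundles on $X$ by
\[c_1(L_i)=\sum_{x\in\Sigma_i}\sum_{j=2}^d\delta_{x,j},\qquad i=1,2.\]

Let $\omega$ be a holomorphic section of the Hodge bundle. Near $x$, write $\omega=G(\alpha,\beta,u)\,d\alpha\wedge du/\alpha$, where $G$ also depends on the point of $M$. Integrating over the circles, we get
\[\int_{\delta_{x,j}}\omega=2\pi i\,\bigl(\Phi(u_{x,j})-\Phi(u_{x,1})\bigr).\]
Here $\Phi$ is holomorphic in $u$ and on $M$, and $\Phi'(u)\equiv G(0,0,u)\pmod{u^d}$ at $x_0$. Let $\sum_{m<d}\lambda_{x,m}(\omega)u^m$ be the remainder in the Weierstrass division of $\Phi$ by $\prod_j(u-u_{x,j})$. Then
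\begin{equation}\label{eq:per}
\frac1{2\pi i}\int_{L_i}\omega=\sum_{x\in\Sigma_i}\sum_{m=1}^{d-1}\lambda_{x,m}(\omega)\,\Psi_{x,m},\qquad \Psi_{x,m}=\sum_{j=2}^d(u_{x,j}^m-u_{x,1}^m).
\end{equation}

At $x_0$, $m\lambda_{x,m}(\omega)$ is the coefficient of $u^{m-1}$ in $G(0,0,u)$. Let $\omega$ run through a basis of the Hodge bundle. By Lemma \ref{ljet}, the matrix $(\lambda_{x,m}(\omega))_{x\in\Sigma_i}$ has rank $h$ at $x_0$, for $i=1,2$. So the $2h$ functions \eqref{eq:per} can be completed to a set of $(d-1)|\Sigma'|$ generators of the ideal $(\Psi_{x,m})_{x\in\Sigma',\,0<m<d}$.

If $\Psi_{x,m}=0$ for $0<m<d$, the first $d-1$ power sums of the $d-1$ numbers $u_{x,j}-u_{x,1}$ vanish, so $u_{x,1}=\dots=u_{x,d}$. Hence this ideal has height $(d-1)|\Sigma'|$. It follows that the $2h$ functions \eqref{eq:per} cut out a locus of codimension $2h$. This is condition (ii), and Proposition \ref{pfrob} is proven.\qed

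\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s:appl}

\subsection{Hyperelliptic fibrations} Let $\mathbb{F}_e\to\P^1$ be a Hirzebruch surface, with fibre class $\mathfrak{f}$ and disjoint sections $C_\infty$ and $C_0\sim C_\infty+e\mathfrak{f}$. Its relative canonical class is $-C_0-C_\infty$.

\begin{prop}\label{phyp} Suppose $p$ odd. Let $S/k$ be a double cover of $\mathbb{F}_e$ branched along a smooth curve $\Delta$. Suppose that $S\to\P^1$ is a Lefschetz fibration of genus $g\ge2$ with at least one singular fibre. Then $H^1(S,\sO_S)=0$. If $S$ is supersingular, then $\rho(S)=b_2(S)$.
\end{prop}

\begin{proof} Write $\Delta\sim2\sL$, with $\sL=(g+1)C_0+b\mathfrak{f}$. The set $\Sigma$ is identified with the ramification divisor of the finite map $\Delta\to\P^1$, and is nonempty. We have $\Delta\cdot C_\infty=2b$. Since $\Delta$ is smooth, there are three cases:
\begin{itemize}
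\item $b>0$;
\item $b=0$, $e>0$ and $C_\infty\cap \Delta=\emptyset$;
\item $2b=-e<0$ and $C_\infty$ is a connected component of $\Delta$.
\end{itemize}
In all cases $b+e>0$. The direct image of $\omega_{S/\P^1}$ is $\bigoplus_{j=1}^g\sO(b+ej)$, which gives $H^1(S,\sO_S)=0$ by duality.

Lift the equation $y^2=f$ of $S$ to $W$, and view it as a section $\sigma$ on $P=\P(\sO\oplus\sL)$. Let $\sE$ be the sum of the summands of degree $\ge0$ in the direct image $\bigoplus_{j=0}^{2g+2}\sO(2b+ej)$ of $2\sL$; it acts by varying $f$. A summand is omitted only in the third case, where $\sE$ consists of the sections vanishing on $C_\infty$. So $H^1(\sE_k(-1))=0$, and $\sE$ generates at $\Sigma$. We must find $\Sigma_1$ and $\Sigma_2$.

Put $I=H^0(S,\omega_{S/\P^1})=H^0(\mathbb{F}_e,\sL-C_0-C_\infty)$ and $D=2gC_0+b\mathfrak{f}$. Choose sections $\gamma_1,\gamma_2$ of $gC_0+C_\infty$ whose ratio is $x^g$, for a fibre coordinate $x$. The elements of $I$ have degree $<g$ in $x$. So the map
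\[I\oplus I\to H^0(\mathbb{F}_e,D),\qquad(\iota_1,\iota_2)\mapsto\gamma_1\iota_1+\gamma_2\iota_2\]
is injective.

On $\Delta$, the divisor $\Sigma$ has class $2\sL-C_0-C_\infty$. A section of $D$ vanishing on $\Sigma$ thus yields a section of $-(b+e)\mathfrak{f}$ on $\Delta$, which must be zero. So it vanishes on $\Delta$, and it is zero because $D\cdot\mathfrak{f}<\Delta\cdot\mathfrak{f}$. Hence $I\oplus I\to k^\Sigma$ is injective.

Choose $\Sigma'\subset\Sigma$ such that $I\oplus I\to k^{\Sigma'}$ is bijective. The Laplace expansion of its determinant gives a partition $\Sigma'=\Sigma_1\sqcup\Sigma_2$ such that $\gamma_iI\to k^{\Sigma_i}$ is bijective for $i=1,2$. This implies condition (2) of Proposition \ref{pfrob}.

Finally, the class $2\sL-\mathfrak{f}-D=2C_0+(b-1)\mathfrak{f}$ has a section vanishing nowhere on $\Sigma$. Indeed, it is base point free if $b>0$. In the other two cases its base locus is contained in $C_\infty$, which does not meet $\Sigma$. Multiplication by this section maps $H^0(D)$ into $H^0(\sE_k(-1))$, which gives condition (1).
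\end{proof}

\subsection{Proof of Theorem \ref{t1}} Over $k$, the local equations of $\Gamma$ glue to a double cover $S_k$ of a $\P^1$-bundle over $\P^1$. A discriminant of valuation $1$ means that the fibre has exactly one node and that the surface is smooth there. So $S_k$ is the minimal regular model of $\Gamma$, and Proposition \ref{phyp} applies. In particular $J$ has no constant part.

By \cite[Th. 4]{K}, with $j$ the inclusion of the generic point, there is an equivariant exact sequence
\[0\to J(k(t))\otimes\Q_l\to H^1(\P^1_k,j_*V_lJ)\to H^2_\tr(S_k,\Q_l(1))\to0 .\]
Since $L(J,s)$ is supersingular, so is $S$. The last term therefore vanishes, by Proposition \ref{phyp}. The middle term has dimension $\delta-4g$ by the Grothendieck--Ogg--\v Safarevi\v c formula, which gives $\rk J(k(t))$.

Frobenius acts with finite order on $J(k(t))$, so $\ord_{s=1}L(J,s)=\rk J(K)$. By \cite{KT}, this equality implies the finiteness of the Tate--\v Safarevi\v c group and the formula for the leading coefficient.\qed

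\subsection{Proof of Theorem \ref{t2}} We work over $k$. Blowing up points affects neither supersingularity nor \eqref{eq:rho}.

a) If $a\le2$, the surface is rational, so let $a\ge3$. Since $p\nmid2(2a-1)$, the branch curve is reflexive \cite{P}. So a general point of $\P^2$ lies on no flex tangent and no bitangent. Blowing up this point and its two preimages, we are in the situation of Proposition \ref{phyp}, with $e=1$ and $g=a-1$.

b) The Gauss map of $S$ is finite, of degree dividing $80$. It is therefore separable, so $S$ and its dual surface are reflexive. A general pencil of planes is then a Lefschetz pencil with $80$ nodes \cite[Exp. XVII]{SGA7}. The monodromy group of a general line section of a reflexive hypersurface is the full symmetric group \cite{BH}; we apply this to the dual surface. It follows that, for a general pencil, all subsets of $\Sigma$ of a given cardinality impose the same number of conditions on quartics. The same holds for cubics containing the axis. In either case $m$ points impose $\min(m,m_0)$ conditions, where $m_0$ is the number imposed by $\Sigma$.

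Let $P$ be the blow-up of $\P^3_W$ along a lift of the axis. Let $\sN$ be the pull-back of $\sO(5)$, and let $\sigma$ be a lift of the equation $f$ of $S$. Take $\sE=\pi_*\sN=\operatorname{Sym}^5(\sO^2\oplus\sO(1))$. Then $H^0(\sE_k(-1))$ is the space of quartics, of dimension $35$. The sections of the relative dualising sheaf are the cubics containing the axis, a space of dimension $16$.

If the axis is $x_2=x_3=0$, then $\Sigma$ is the reduced complete intersection $f=\partial f/\partial x_0=\partial f/\partial x_1=0$, of type $(5,4,4)$. Its ideal contains no cubic and a $2$-dimensional space of quartics. So any $16$ points of $\Sigma$ impose $16$ conditions on our cubics, and any $33$ points impose $33$ conditions on quartics. Proposition \ref{pfrob} applies to any two disjoint subsets $\Sigma_1,\Sigma_2$ of cardinality $16$.\qed

\begin{qn} Theorem \ref{t3} needs at least $2p_g$ moduli. Surfaces of large degree in $\P^3$ have only about $p_g$. Is there a family containing a given supersingular $H^2_\tr$ on which the argument can still be run?
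\end{qn}

\end{document}
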